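\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Random groups on the line and on the circle]{Actions of random groups on the line and on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

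\begin{abstract}
We show that a generic finitely presented group is left-orderable, and that this property is lost at a polynomial number of relators. Consider a group with $m\ge2$ generators and $R$ random relators of length $L\to\infty$. We first use a count of boundary points to show that, for $R\ge CL^2$, every action of the group on the circle has image of order at most two. In particular this holds in Gromov's model at every positive density. We then show that for $R\le L^c$, and so for every fixed number of relators, the group acts faithfully on the line. Both statements hold with probability tending to one, with positive constants depending only on $m$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and preliminaries}

The question behind this work is whether a typical finitely presented group acts on a one-dimensional manifold. Recall that a group is \emph{left-orderable} if it has a linear order invariant under left multiplication. A countable group is left-orderable if and only if it acts faithfully on $\R$ by increasing homeomorphisms. For this and the other standard facts on ordered groups used below, see \cite{DNR}.

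We next recall the model of random groups. Fix $m\ge2$, let $F$ be the free group on a set $S$ of $m$ generators, and put $q=2m-1$. A \emph{letter} is an element of $S\cup S^{-1}$.

\begin{defin}
The random group $\Ga(m,R,L)$ is $\langle S\mid r_1,\dots,r_R\rangle$, where the $r_i$ are independent and uniformly distributed among the cyclically reduced words of length $L$. A property holds \emph{with high probability} if its probability tends to $1$ as $L\to\infty$. Here $R$ may depend on $L$.
\end{defin}

For constant $R$ this is the \emph{few-relator model} of a generic finitely presented group. For $R=\lfloor q^{dL}\rfloor$ it is Gromov's model at \emph{density} $d$. See \cite{AO,Gr,Ol}.

Gromov conjectured that random groups have no smooth actions on compact manifolds (see \cite[Conjecture 4.22]{Fu}). In this direction Orlef \cite{Or1} proved that at every positive density they have no nontrivial left-orderable quotients; for the triangular model see \cite{Or2}. As for the circle, at densities above $1/3$ random groups have property (T) \cite{Zu,KK}. By a theorem of Navas \cite{Na}, their actions of class $C^{1+\al}$, $\al>1/2$, then have finite image. These results leave open the case of circle homeomorphisms, and they say nothing about the few-relator model.

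In the latter model the case $R=1$ is classical, since torsion-free one-relator groups are locally indicable \cite{Br,Ho}. For any fixed $R$, the theorems of Wise \cite{Wi} and Agol \cite{Ag} give a left-orderable subgroup of finite index. More structure is known for $R<m$, see \cite{KKW}. To the best of our knowledge, it has remained open whether the generic group itself is left-orderable. Note that for $R\ge m$ its abelianization is finite, so that local indicability is not available.

We settle both problems by the following two results (the proofs are completed in Sections \ref{s:random} and \ref{s:circle} respectively).

\begin{thm}\label{t:A}
For every $m\ge2$ there is $c>0$ such that, if $1\le R\le L^c$, then with high probability $\Ga(m,R,L)$ is left-orderable.
\end{thm}

\begin{thm}\label{t:B}
For every $m\ge2$ there is $C$ such that, if $L\ge4$ and $R\ge CL^2$, then with probability at least $1-e^{-L^2}$ every homomorphism $\Ga(m,R,L)\to\Homeo(S^1)$ has image of order at most two, and is trivial if $L$ is odd.
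\end{thm}

Our starting point is the work of Glasner and Megrelishvili \cite{GM}, who show that families of monotone maps on treelike spaces are combinatorially small. Following Seidler \cite{Se}, they count boundary points: each homeomorphism contributes a bounded number of them, however wild it is. For Theorem \ref{t:B} we use the fact that on the circle this count does not depend on the action. It allows us to approximate all the actions of $F$, on words of length $L$, by $e^{O(L^2)}$ finite automata. The plan of making random relators meet the languages of a small family of automata is due to Dahmani, Guirardel and Przytycki \cite{DGP}. It is also used in \cite{Or1}, with languages of exponentially small probability. Our rounding procedure is a version of the one used by Meka and Zuckerman \cite{MZ} for monotone branching programs. For an analogue of Theorem \ref{t:B} for linear representations see \cite{KL}.

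In the second part of the paper we use monotone, non-injective maps, of the kind that form the enveloping semigroups in \cite{GM}, in order to construct actions. In Section \ref{s:frames} we show that two suitable closed orbits for each relator are enough to produce an action of the group on $\R$. In Section \ref{s:model} we describe a system of monotone maps with many free parameters. In Section \ref{s:random} we choose these parameters while reading the random relators, and so steer the orbits until they close up. The last section contains some consequences and a question.

All actions are on the right.

\section{Groups with many relators do not act on the circle}\label{s:circle}

In this section $w=s_1\cdots s_L$ is a uniformly random \emph{reduced} word, $L\ge4$, and $F^{ev}$ is the subgroup of words of even length.

\begin{lem}\label{l:move}
Let $F$ act on a set, and let $x$ be a point which is not fixed by $F^{ev}$. Then, with probability at least $q^{-3}$, the word $w$ is cyclically reduced and $xw\ne x$.
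\end{lem}

\begin{proof}
It suffices to show that every reduced word $u=s_1\cdots s_{L-3}$ has a cyclically reduced extension of length $L$ which moves $x$. Suppose that $u$ has none. Call a reduced word $pt$ of length two admissible if $t\ne s_1^{-1}$. There are at least four letters. So, given admissible words $pt$ and $p't'$, there is a letter $s$ for which $uspt$ and $usp't'$ are both cyclically reduced. Then $x(pt)^{-1}=xus=x(p't')^{-1}$. Thus the point $z=x(pt)^{-1}$ is the same for all admissible words.

For arbitrary letters $p,p'$ choose $t$ such that $pt$ and $p't$ are admissible. We get $zp=xt^{-1}=zp'$. Hence $F^{ev}$ fixes $z$, and $x=zpt=z$, a contradiction.
\end{proof}

\begin{lem}\label{l:count}
For every integer $W\ge1$ there is a family of at most $64^{2mLW}$ sets of reduced words of length $L$ with the following property. For every action of $F$ on $S^1$ by homeomorphisms and every $x\in S^1$, some set $\cL$ of the family consists of words which move $x$ and satisfies
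$$
\Pr(xw\ne x\ \text{and}\ w\notin\cL)\le 4L/W.
$$
\end{lem}

\begin{proof}
Fix the action and $x$. For $0\le j\le L$ put $Y_j=x(s_{j+1}\cdots s_L)^{-1}$, so that $Y_j=Y_{j-1}s_j$ and $Y_L=x$. Using quantiles, choose a set $G_j\subset S^1$ of at most $W$ points, containing $x$, such that $Y_j$ falls in each component of $S^1\setminus G_j$ with probability at most $1/W$. The \emph{cells} of $G_j$ are these open arcs and the points of $G_j$.

Put $Z_0=\{x\}$, and let $Z_j$ be the union of the cells of $G_j$ which meet $Z_{j-1}s_j$. Then $Z_j$ is connected, depends only on $s_1,\dots,s_j$, and contains $xs_1\cdots s_j$. Hence all the words in
$$
\cL=\{w: x\notin Z_L\}
$$
move $x$.

A connected subset of the circle has at most two boundary points, and a cell which meets both the set and its complement contains one of them. So $Z_j\setminus Z_{j-1}s_j$ is covered by at most two open cells. Given $s_1,\dots,s_j$, the law of $s_{j+1}\cdots s_L$ is at most twice its unconditional law. Therefore
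$$
\Pr(Y_j\in Z_j\setminus Z_{j-1}s_j)\le4/W.
$$
If $xw\ne x$ and $w\notin\cL$, then $Y_0\notin Z_0$ and $Y_L\in Z_L$. The above event then occurs for the first $j$ with $Y_j\in Z_j$. This proves the required inequality.

It remains to count the possible sets $\cL$. Number the cells of each $G_j$ in cyclic order, starting from $\{x\}$. Then $\cL$ is determined by the incidence relations between the $s$-images of the cells of $G_{j-1}$ and the cells of $G_j$, for the $2mL$ pairs $(j,s)$. To specify one such relation, list the points of $G_j\cup G_{j-1}s$ in cyclic order from $x$. Record to which of the two sets each point belongs, which point is $xs$, and whether $s$ preserves the orientation. There are at most $4^{2W}\cdot2W\cdot2\le64^W$ possibilities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Apply Lemma \ref{l:count} with $W=8q^3L$. Call a member of the family large if it contains a proportion at least $q^{-3}/2$ of the cyclically reduced words of length $L$. The probability that some large member contains no relator is at most
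$$
64^{16mq^3L^2}\exp(-q^{-3}R/2).
$$
For a suitable $C$ this is at most $e^{-L^2}$.

Suppose that every large member contains a relator, and let the group act on $S^1$. If a point $x$ were not fixed by $F^{ev}$, then by the two lemmas there would be a large member consisting of words which move $x$. But relators fix $x$. Thus $F^{ev}$ acts trivially. When $L$ is odd, $F$ is generated by $F^{ev}$ and $r_1$, so the action is trivial.
\end{proof}

\section{Frames and actions on the line}\label{s:frames}

This section and the next are deterministic. Let $\Ga=\langle S\mid r_1,\dots,r_R\rangle$, where $r_i=s_{i,1}\cdots s_{i,L}$ is cyclically reduced. The second index is taken modulo $L$ and is called the \emph{time}.

\begin{defin}
The presentation is \emph{$\La$-separated} if every generator occurs in it, and the $2RL$ words of length $\La$ read in the cyclic words $r_i^{\pm1}$, from all possible starting places, are pairwise distinct.
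\end{defin}

Let $V=\{1,\dots,R\}\times\Z/L\Z\times\Z$. Join $(i,j-1,k)$ to $(i,j,k)$ by a \emph{forward edge} labelled $s_{i,j}$. Its reverse is a \emph{backward edge} labelled $s_{i,j}^{-1}$. Thus we have one cycle reading $r_i$ for every $k\in\Z$.

\begin{defin}\label{d:frame}
A \emph{frame} is an injective map $V\to\R$, $(i,j,k)\mapsto x^k_{i,j}$, whose values are called \emph{marked points}, such that:
\begin{itemize}
\item[(F1)] $x^k_{i,j}<x^{k+1}_{i,j}$ and $x^{k+2}_{i,j}=x^k_{i,j}+1$.
\item[(F2)] For each letter $s$, the partial map of $\R$ which sends the initial point of every edge labelled $s$ to its terminal point is increasing.
\item[(F3)] For each $i$ there are disjoint sets $J_i^0,J_i^1$, each consisting of $2\La+4$ consecutive times, such that $(x^k_{i,j},x^{k+1}_{i,j})$ contains no marked point when $j\in J_i^{k\bmod2}$.
\end{itemize}
\end{defin}

Fix a $\La$-separated presentation with a frame. A \emph{strip} $\al=(i,k)$ is the cyclic sequence of intervals $U^\al_j=[x^k_{i,j},x^{k+1}_{i,j}]$. When we work with one strip we write $s_j$ for its letters, and shift the time so that the set in (F3) is $J=\{-\La-2,\dots,\La+1\}$.

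The intervals $U^\al_j$ with $-\La-1\le j\le\La$ form the \emph{neck} of $\al$. The intervals $U^\al_{-\La-2}$ and $U^\al_{\La+1}$ are its \emph{funnels}. The \emph{gate} of $\al$ is the middle step of the neck, from $U^\al_{-1}$ to $U^\al_0$ with label $s_0$. It can also be passed in reverse, with label $s_0^{-1}$. By (F3) and injectivity, the neck intervals and funnels of all the strips are pairwise disjoint.

We first extend the frame to an action of $F$ in which an orbit along a strip meets at most one gate besides its own.

\begin{lem}\label{l:gate}
The maps in {\rm(F2)} extend to an action of $F$ on $\R$ by increasing homeomorphisms, commuting with integer translations, with the following property.

Let $\al$ be a strip and $1\le j\le L-1$. Suppose that the initial interval $B$ of a gate with label $s_j$ meets the interior of $U^\al_{j-1}$. Then $B$ lies in this interior. Define $B_0,\dots,B_{L-1}$ by $B_{j-1}=B$ and $B_n=B_{n-1}s_n$. Then each $s_n$ is affine on $B_{n-1}$, and for $n\ne j$ the interval $B_{n-1}$ is disjoint from the initial intervals of all gates with label $s_n$.
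\end{lem}

\begin{proof}
We enlarge the partial maps in finitely many steps, always periodically, and keeping the maps of $s$ and $s^{-1}$ mutually inverse. First let $s_j$ map $U^\al_{j-1}$ affinely onto $U^\al_j$ for all strips and all $-\La-1\le j\le\La+1$. By (F3) the maps remain increasing.

We maintain a locally finite family of disjoint compact intervals, called \emph{blocks}, such that for every block and every letter $s$
\begin{equation}\label{e:block}
\text{$s$ is either affine on the whole block or defined nowhere on it.}
\end{equation}
Initially the blocks are the neck intervals.

Suppose that $s$ is undefined on a block $Q$. Then $Q$ lies in a gap $(u,u')$ of the domain of $s$, and $(us,u's)$ is a gap of the domain of $s^{-1}$. By \eqref{e:block}, a block containing $us$ does not enter this gap. So we can choose a nondegenerate compact interval $Q'\subset(us,u's)$, close to $us$, which misses all blocks and all marked points. Declare $Q'$ a block, a \emph{child} of $Q$, and let $s$ map $Q$ affinely onto $Q'$. Do the same for the integer translates. The domain of each letter is a union of marked points, blocks and funnels, and $Q'$ is either inside a given funnel or disjoint from it. Hence \eqref{e:block} is preserved.

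Starting from the neck intervals, construct all the children for $L$ generations. Then extend the maps affinely over the remaining gaps. This defines the action.

Now let $\al,j,B$ be as in the statement. There is no marked point in the interior of $B$, so $B\subset U^\al_{j-1}$. If the two intervals had a common endpoint, they would belong to the same relator and the same time, hence coincide. Step $j$ would then be the gate of $\al$, which it is not. So $B$ lies in the interior of $U^\al_{j-1}$, and every $B_n$ lies in the interior of $U^\al_n$.

Follow the intervals forward from $B_{j-1}$ to $B_{L-1}$, or backward from $B_j$ to $B_0$. In both cases we read a reduced word, and the first step is the given gate. A step from a block can only go
\begin{enumerate}
\item along a neck;
\item to a child;
\item from a block inside a funnel into the adjacent end of the neck;
\item to the parent; or
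\item from the end of a neck to the funnel.
\end{enumerate}
Steps of the first three kinds are affine and lead into a block. As long as only these have occurred, a step of kind (4) is impossible, because a child is entered from its parent and the word is reduced.

Suppose that we make $\La$ consecutive steps along a neck. By separation, this neck belongs to a strip of the same relator as $\al$, and its times agree with ours. Since $B_n$ is interior to $U^\al_n$, that strip is $\al$ itself. Call such a run \emph{aligned}.

The first run is not aligned, since $B\ne U^\al_{j-1}$. It therefore stops before the end of its neck, and the next step, if any, goes to a child. Every later run starts at an end of a neck and, by reducedness, can only move inward. If it has fewer than $\La$ steps, it does not reach the gate, and again the next step goes to a child. If it has $\La$ steps, it is aligned. We have then arrived at time $L-1$ or $0$, where the sequence ends. Thus kinds (4) and (5) never occur, and no second gate is met.
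\end{proof}

We now solve the relations by redefining the generators on the gates. The contraction argument is of the type used for fractal interpolation functions \cite{Ba}.

\begin{thm}\label{t:frame}
If a $\La$-separated presentation has a frame, then $\Ga$ acts on $\R$ by increasing homeomorphisms in such a way that some point has a free stabilizer. In particular $\Ga$ is left-orderable.
\end{thm}

\begin{proof}
Consider the families $f=(f_\al)$ of increasing homeomorphisms $f_\al:U^\al_{-1}\to U^\al_0$ which are compatible with integer translations. They form a complete metric space with the distance
$$
\max_\al\max\left\{\frac{\|f_\al-f'_\al\|_\infty}{|U^\al_0|},\
\frac{\|f_\al^{-1}-(f'_\al)^{-1}\|_\infty}{|U^\al_{-1}|}\right\}.
$$
Given $f$, modify the action of Lemma \ref{l:gate} by using $f_\al$ on the gate of each $\al$. Let
$$
\Phi_\al(f):U^\al_0\to U^\al_{L-1}=U^\al_{-1}
$$
be the map by which $s_1\cdots s_{L-1}$ now acts.

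Each pair $(j,B)$ as in Lemma \ref{l:gate} gives intervals $B_0$ and $B_{L-1}$ in the interiors of $U^\al_0$ and $U^\al_{-1}$. By the lemma, the intervals $B_0$ of different pairs are disjoint. On $B_0$ the map $\Phi_\al(f)$ is some $f_\beta^{\pm1}$, rescaled affinely to a map from $B_0$ onto $B_{L-1}$. Outside these intervals it does not depend on $f$. Up to translation there are finitely many strips and pairs, so all the ratios $|B_0|/|U^\al_0|$ and $|B_{L-1}|/|U^\al_{-1}|$ are bounded by some $\gamma\in(0,1)$.

It follows that $f\mapsto(\Phi_\al(f)^{-1})_\al$ is a $\gamma$-contraction. Take for $f$ its fixed point. Then going once around any strip gives the identity. At each time the intervals of the strips of $r_i$ cover $\R$. So every $r_i$ acts trivially, and we have an action of $\Ga$.

We turn to the stabilizers. A point $u$ of $\mathcal U=\bigcup_\al U^\al_0$ determines a \emph{gate edge}, from $f_\al^{-1}(u)$ to $u$. It also determines a closed orbit along the strip $\al$, which passes through that edge. If $u$ lies in one of the intervals $B_0$, this orbit makes exactly one more passage through a gate edge, say that of $\psi(u)\in\mathcal U$. For the other interior points $u$ it makes none.

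The map $\psi$ sends each $B_0$ homeomorphically onto some $U^\beta_0$. Define the size of an interval $I\subset U^\al_0$ to be
$$
|I|/|U^\al_0|+|f_\al^{-1}(I)|/|U^\al_{-1}|\le2.
$$
By the description of $\Phi_\al(f)=f_\al^{-1}$ on $B_0$, the map $\psi$ multiplies sizes by at least $1/\gamma$. Hence the closed set where all the iterates of $\psi$ are defined contains no interval. By Baire's theorem there is a point $x$ whose orbit $O$ misses this set and all the marked points.

Let $Y$ be the cover of the presentation complex of $\Ga$ with vertex set $O$. Its fundamental group is the stabilizer of $x$. The $2$-cells of $Y$, and also its gate edges, are indexed by $O\cap\mathcal U$. Let the rank of $u\in O\cap\mathcal U$ be the number of times $\psi$ can be applied to $u$. Let $Y_0$ be the $1$-skeleton without the gate edges, and obtain $Y_{n+1}$ from $Y_n$ by adding the gate edges and the $2$-cells of rank $n$. Each new edge is a free face of its own $2$-cell, so $Y_{n+1}$ deformation retracts to $Y_n$. Therefore $\pi_1(Y)=\pi_1(Y_0)$ is free.

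Finally, left-order this stabilizer. Declare $g\in\Ga$ positive if $xg>x$, or if $g$ is a positive element of the stabilizer. This is the positive cone of a left order on $\Ga$.
\end{proof}

\section{Syllables, monotone moves and closed paths}\label{s:model}

Write $S=\{a_1,\dots,a_{m-1},b\}$. The construction below is modelled on a planar structure on the tree of the Magnus splitting of $F$, in which $b$ is the stable letter. For the relation between orders and trees see \cite{DS}. We give the construction directly.

\subsection{Orders with many free signs}

Let $E=\langle a_1,\dots,a_{m-1}\rangle$, let $u\mapsto u'$ be an isomorphism onto a second copy $E'$, and put $A=E*E'$. Let $\rho:A\to E$ be the retraction which kills $E'$. Fix a bi-invariant order $\prec$ on the free group $A$.

Let $A$ act on $\R$ by $za_i=2z$ and $za_i'=z+1$, and let $K\supset E$ be the stabilizer of $0$. For $g\in K$ and an integer $n\ge1$, let $\lambda_n(g)$ be the signed number of times that the path from $0$ along $g$ uses the $a_1$-edge from $n$ to $2n$. Each $\lambda_n:K\to\Z$ is a homomorphism which vanishes on $E$. The \emph{type} of $g\in K$ is the least $n$ with $\lambda_n(g)\ne0$, if there is one.

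For a sequence of signs $\eps=(\eps_n)_{n\ge1}$ define
$$
\sigma_\eps(g)=
\begin{cases}
\sgn(0g)&\text{if }g\notin K,\\
\eps_n\sgn\lambda_n(g)&\text{if $g\in K$ has type $n$},\\
\text{the $\prec$-sign of }g\rho(g)^{-1}&\text{otherwise.}
\end{cases}
$$
This function vanishes exactly on $E$, changes sign under inversion, and is invariant under multiplication by $E$ on either side. The set where it is positive is a semigroup. (In the third case use the fact that $g\succ\rho(g)$ and $h\succ\rho(h)$ imply $gh\succ\rho(gh)$.) So the rule
$$
Eg<Eh\iff\sigma_\eps(hg^{-1})=1
$$
defines an $A$-invariant linear order on $E\backslash A$. The \emph{real coordinate} $Eg\mapsto0g$ is nondecreasing for this order.

Put $\Omega=(E\backslash A)\times\{-1,0\}$ and $o=(E,0)$, with $A$ acting on the first factor. Order the pairs $(Eg,\kappa)$ first by the real coordinate, then by $\kappa$, and then by $Eg$. This \emph{$\eps$-order} on $\Omega$ is $A$-invariant, and on $(E\backslash A)\times\{0\}$ it is the order above.

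Every type has a short representative. Write $a=a_1$. The binary expansion of $n$ gives a positive word $w_n$ in $a,a'$ with $0w_n=n$, which starts with $a'$ and has length at most $2\log_2n+1$. Put
\begin{equation}\label{e:gn}
g_n=w_n\,aa'a'a^{-1}(a')^{-1}\,w_n^{-1}.
\end{equation}
The middle part runs through the cycle $n,\ 2n,\ 2n+1,\ 2n+2,\ n+1,\ n$. Hence $g_n$ has type $n$ and $\lambda_n(g_n)=1$.

\subsection{Syllables}

In a reduced word, or a cyclically reduced cyclic word, call an occurrence of $t\in\{b,b^{-1}\}$ a \emph{break} if the preceding occurrence of $b^{\pm1}$ is also $t$. A \emph{syllable} is the subword after one break, up to and including the next break. A syllable after a break $t$ has one of the forms
$$
u_1t,\qquad u_1t^{-1}u_2t^{-1},\qquad u_1t^{-1}u_2tu_3t,\qquad\dots
$$
We identify it with the tuple $\xi=(u_1,\dots,u_d)$ of elements of $E$, in which only the last entry may be trivial. Its length is $|\xi|=d+\sum|u_i|$, and its \emph{value} is $\bar\xi=u_1'u_2u_3'\cdots\in A$.

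We say that $\xi$ is \emph{turning} if $d$ is even. By a syllable of type $n$ we mean a turning syllable whose value has type $n$. Put
$$
\Delta_\eps(\xi)=
\begin{cases}\sigma_\eps(\bar\xi)\in\{\pm1\}&\text{if $\xi$ is turning},\\0&\text{otherwise.}\end{cases}
$$
The involution
\begin{equation}\label{e:inv}
(u_1,\dots,u_{d-1},u_d)\mapsto(u_{d-1}^{-1},\dots,u_1^{-1},u_d)
\end{equation}
of the turning syllables preserves length and type, and reverses $\Delta_\eps$.

The word \eqref{e:gn} is reduced, and it begins and ends in $E'$. So it is the value of a turning syllable $\xi_n$ with trivial last entry, and
\begin{equation}\label{e:length}
|\xi_n|\le8\log_2n+15.
\end{equation}

\subsection{Positions and moves}

Fix an integer $\ell\ge1$ and an even integer $P>0$. For each \emph{level} $h\in\Z$ fix a sequence of signs $\eps^h$, with $\eps^{h+P}=\eps^h$ and $\eps^h_{2^\ell}=1$.

A \emph{position} is a triple $(h,e,\om)\in\Z\times\{0,1\}\times\Omega$, where $\om\ne o$ if $e=0$. Put $\beta_h=(h,1,o)$. Let $C_h^-$ and $C_h^+$ be the sets of positions $(h,1,\om)$ with $\om<o$ and $\om>o$, respectively, in the $\eps^h$-order. Define $D_h^\pm$ in the same way with $e=0$. Each of these sets carries the $\eps^h$-order. We order all the positions by
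$$
C_h=\big(C_h^-<\beta_h<C_h^+\big),\qquad
I_h=\big(D_{h-1}^+<C_h<D_{h+1}^-\big),\qquad I_h<I_{h+1}.
$$

Put $t_h=b$ for odd $h$ and $t_h=b^{-1}$ for even $h$. The \emph{moves} from a position in $I_h$ are as follows.
\begin{itemize}
\item The letter $a_i^{\pm1}$ multiplies $\om$ by $a_i^{\pm1}$ if $e=0$, and by $(a_i')^{\pm1}$ if $e=1$.
\item The letter $t_h$ sends the position to $\beta_h$.
\item The letter $t_h^{-1}$ replaces $e$ by $1-e$. This move is undefined at $\beta_h$.
\end{itemize}
The map $\Theta(h,e,\om)=(h+P,e,\om)$ preserves the order and commutes with the moves.

An \emph{$s$-pair} is a pair of positions $(\pi,\pi')$ such that $s$ moves $\pi$ to $\pi'$, or $s^{-1}$ moves $\pi'$ to $\pi$. Two pairs \emph{cross} if their first entries and their second entries are in opposite strict orders.

\begin{lem}\label{l:cross}
No two $s$-pairs cross. In particular each move is nondecreasing.
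\end{lem}

\begin{proof}
The letter $a_i$ acts by an order automorphism on each of the convex sets $C_h$ and $D_h^\pm$. For odd $h$, the $b$-pairs are described by the columns of the table
$$
\begin{array}{ccccccc}
I_h&D_h^+&C_{h+1}^-&\beta_{h+1}&C_{h+1}^+&D_{h+2}^-&I_{h+2}\\[2pt]
\beta_h&C_h^+&D_{h+1}^-&I_{h+1}&D_{h+1}^+&C_{h+2}^-&\beta_{h+2}.
\end{array}
$$
Both rows increase. Each column is either an increasing bijection or has a single point on one side.
\end{proof}

Start at $\beta_h$, after a break $t_h$, and read a syllable $\xi$. Before its last letter the positions are $(h,e,(Eg,0))$, where $g$ is the part of $\bar\xi$ read so far. Since $D_h^\pm\subset I_{h\pm1}$, the last letter leads to $\beta_{h'}$, where
\begin{equation}\label{e:step}
h'=h+\Delta_{\eps^h}(\xi),
\end{equation}
and that letter is $t_{h'}$. We say that $\xi$ was \emph{read from level $h$}.

We allow one exception to these rules. Let $n=2^\ell$ and $\xi_*=\xi_n$, so that $w_n=a'a^\ell$. Ordinarily $\xi_*$ leads from $\beta_h$ to $\beta_{h+1}$. Its value uses the $a'$-edge from $2n$ to $2n+1$ exactly once. A \emph{jump} consists in making this move and at the same time changing $\kappa$ from $0$ to $-1$. Since $(Eg_n,-1)<o$, after a jump the syllable leads to $\beta_{h-1}$ instead.

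Call a syllable \emph{long} if its length exceeds $\ell$. Along a syllable which is not long, the real coordinate never exceeds $2^\ell$ in absolute value.

\subsection{From closed paths to frames}

A \emph{closed path} for $r_i$ is a sequence of positions $\pi_j$, $j\in\Z/L\Z$, in which $\pi_j$ is obtained from $\pi_{j-1}$ by a move or a jump with the letter $s_{i,j}$. We require that $r_i$ has breaks and that each break leads to some $\beta_h$.

A position $(h,e,(Eg,\kappa))$ on a closed path determines the word read since the last break. Indeed, $g$ is trivial or begins in $E'$, so it is determined by $Eg$, and $h,e,g$ determine that word. In particular, on closed paths,
\begin{equation}\label{e:enter}
\text{a position determines the letter by which it was entered.}
\end{equation}

\begin{prop}\label{p:paths}
Suppose that the presentation is $\La$-separated, and that each $r_i$ has two closed paths $\pi^0_i,\pi^1_i$ such that:
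\begin{itemize}
\item[(P1)] $\pi^0_{i,j}\le\pi^1_{i,j}\le\Theta\pi^0_{i,j}$ for all $j$.
\item[(P2)] Each of these two inequalities is an equality for some $3\La+3$ consecutive times.
\item[(P3)] If a path jumps in a syllable read from level $h$, then no other occurrence of a long syllable, in any relator, is read by any of the paths from a level congruent to $h$ modulo $P$.
\end{itemize}
Then the presentation has a frame.
\end{prop}

\begin{proof}
Define $\pi^k_i$ for all $k\in\Z$ by $\pi^{k+2}_i=\Theta\pi^k_i$. The position of a vertex $y=(i,j,k)\in V$ is $\pi(y)=\pi^k_{i,j}$. Its \emph{history} is the sequence $(\pi^k_{i,j},\pi^k_{i,j-1},\dots)$. By \eqref{e:enter} and separation, the first $\La$ terms of the history determine $i$ and $j$. Also $\pi^k_i\le\pi^{k+1}_i$, with strict inequality at some time by (P2). So the lexicographic order of histories is a linear order on $V$, and $(i,j,k)<(i,j,k+1)$.

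Only finitely many vertices have their position in a given $I_h$. Hence $V$ has the order type of $\Z$, and $k\mapsto k+2$ is a positive translation. After rescaling we get an increasing map $V\to\R$ which satisfies (F1).

If the histories of $(i,j,k)$ and $(i,j,k+1)$ have the same first $\La$ terms, then any vertex between them also has these terms. It would be of the form $(i,j,k')$, which is impossible. The two equalities in (P2) cannot hold at the same time. So (P2) gives (F3).

To prove (F2), let $y\to y'$ and $z\to z'$ be two edges with the same label $s$. If they come from the same occurrence of a letter in a relator, then both ends are ordered by $k$. Assume that they come from different occurrences.

We claim that $(\pi(y),\pi(y'))$ and $(\pi(z),\pi(z'))$ do not cross. If there is no jump this is Lemma \ref{l:cross}. Otherwise we may assume, reversing both edges if necessary, that $s=a_1$ and that $y\to y'$ is a jump in $C_h$. If $\pi(z)\notin C_h$ there is no crossing, because $a_1$-edges preserve the convex sets $C_{h'}$ and $D_{h'}^\pm$. If $\pi(z)\in C_h$, then by (P3) its real coordinate differs from that of $\pi(y)$, which is $2^{\ell+1}$. Both edges add $1$ to the real coordinate, so again there is no crossing. This proves the claim. It also shows that $\pi(z)\ne\pi(y)$ when $y\to y'$ is a jump.

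Suppose that both edges are forward and $y<z$. Then $\pi(y')\le\pi(z')$. This follows from the claim if $\pi(y)<\pi(z)$; and if $\pi(y)=\pi(z)$, both edges make the same move. The history of $y'$ is $\pi(y')$ followed by the history of $y$, and similarly for $z'$. Hence $y'<z'$. The case of two backward edges follows by reversing them.

Finally, let $y\to y'$ be forward and $z\to z'$ backward. Then $z$ is entered by $s^{-1}$ while $y$ is not, and $y'$ is entered by $s$ while $z'$ is not. By \eqref{e:enter}, $\pi(y)\ne\pi(z)$ and $\pi(y')\ne\pi(z')$. The claim now gives the same strict order at both ends.
\end{proof}

\section{Groups with few relators are left-orderable}\label{s:random}

We now find the paths of Proposition \ref{p:paths} for random relators. By \eqref{e:inv}, the level in \eqref{e:step} performs a random walk without drift. However, a sign $\eps^h_n$ need not be chosen until it is first used, and then it can be chosen in our favour. This is the mechanism of the excited random walks of Benjamini and Wilson \cite{BW} and Zerner \cite{Ze}.

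Throughout, $R\le L^c$ and $L$ is large. A probability is \emph{negligible} if it decays faster than every power of $L$. We will use the following standard estimate.

\begin{lem}\label{l:escape}
Let $X_0,X_1,\dots$ be an adapted process, run up to a stopping time. Suppose that its increments have absolute value at most $2$ and conditional mean at least $v\in(0,1]$. Then the probability that $X_n\le X_0-1$ for some $n$ is at most $e^{-v/4}$.
\end{lem}

\begin{proof}
Since $e^{-y}\le1-y+y^2$ for $|y|\le1$, the process $e^{-vX_n/4}$ is a supermartingale. Apply the maximal inequality.
\end{proof}

\subsection{Random syllables and the choice of parameters}

Put $\La=\lceil\log^2L\rceil$. With high probability the presentation is $\La$-separated. Indeed, fix two different readings of length $\La$. By rotation invariance we may assume that neither passes the end of a relator. At the cost of a factor $4$ we may also replace the one or two relators involved by random reduced words. A word cannot overlap its own inverse inside a reduced word. So, if the readings agree, there are $\La$ letters each of which is prescribed by an earlier letter. This has probability at most $q^{-\La}$, and there are at most $(2RL)^2$ pairs of readings. Clearly all the generators occur with high probability.

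The letters of a random reduced word form an irreducible aperiodic Markov chain with uniform stationary law. Conditioning on being cyclically reduced therefore changes the law of the first $L-\lceil\sqrt L\rceil$ letters by a negligible amount in total variation. We may thus assume that these initial segments of $r_1,\dots,r_R$ are taken from independent infinite random reduced words.

In such a word, after the first $b^{\pm1}$, each letter is a break with conditional probability exactly $1/q$. The syllables after the first break are independent, and
$$
\Pr(\xi)=q^{-|\xi|},\qquad\Pr(\xi\text{ is long})=\theta:=(1-1/q)^\ell.
$$
Put $N=\lfloor(L-L^{2/3})/q\rfloor$. By Chernoff's inequality, outside a negligible event, the first $N$ syllables of each word lie in the above initial segment and leave at most $2L^{2/3}$ letters of the cyclic relator uncovered.

In what follows $C_1,C_2,C_3\ge1$ depend on $m$ but not on $c$. By \eqref{e:length}, each type $n\le L^{2c}$ has probability at least $L^{-C_1c}$. These probabilities fall into $O(\log L)$ dyadic ranges. So there are $\delta\ge L^{-C_1c}$ and a set $\cT$ of
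$$
M\ge R\log^3L
$$
types $n\le L^{2c}$, each having probability in $[\delta,2\delta]$. Put
$$
v=M\delta/18,\qquad n_1=\lceil v^{-1}\log^2L\rceil,\qquad n_2=18Rn_1.
$$
Then $L^{-C_1c}\le v\le1/18$ and $Rn_1n_2\le L^{(2C_1+3)c}$. Take $\ell=\lceil C_2c\log L\rceil$, with $C_2$ so large that $2^\ell>L^{2c}$ and
\begin{equation}\label{e:theta}
Rn_1n_2\,\theta\to0.
\end{equation}
By \eqref{e:length}, $\Pr(\xi_*)\ge L^{-C_3c}$. Now fix $c=1/(10\max\{C_1,C_3\})$, so that
\begin{equation}\label{e:v}
v\ge L^{-1/10},\qquad\Pr(\xi_*)\ge L^{-1/10}.
\end{equation}
Finally, let $P$ and $H$ be even integers nearest to $0.9\,vN$ and $0.2\,vN$.

\subsection{The steering procedure}

Set $\eps^h_n=1$ for all $n\notin\cT$. The remaining signs, indexed by $n\in\cT$ and the residues $h\bmod P$, are initially unassigned. We treat the relators one after another, and reveal the first $N$ syllables of each, one syllable per step. At each step one or two \emph{walkers} read the new syllable and change their levels by \eqref{e:step}. Two walkers which are present together will always be at different residues.

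Each walker has a prescribed \emph{drift} $d\in\{v,-9v\}$, which we impose as follows. Before a step, let $p$ be the total probability of the types whose signs are unassigned at the walker's residue. If the new syllable has one of these types, assign the corresponding sign at random, in such a way that the walker goes up with probability $(1+d/p)/2$. By \eqref{e:inv}, the other syllables contribute zero to the mean. So the increment of the walker has conditional mean exactly $d$.

We abort the whole procedure as soon as at least $M/2$ signs have been assigned at one residue. Until then $p\ge M\delta/2=9v$, so the rule makes sense.

The walkers of a relator are the following. The \emph{main walker} has drift $v$ and makes all $N$ steps. It starts at the level $h_0\in\{0,1\}$ for which $t_{h_0}$ is the first break. Every other walker has drift $-9v$. Its \emph{gap} is the level of the main walker minus its own level. The gap is even, and the walker is removed when the gap reaches $0$ or $P$.

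One such walker, the \emph{guide}, starts together with the main walker, at level $h_0+H-P$. The rest are \emph{followers}. They are launched in two \emph{rounds}, which consist of the steps in $[N/4,N/2)$ and in $[N/2,3N/4)$. A follower \emph{fails} if its gap reaches $0$, and \emph{succeeds} if it reaches $P$.

Call a residue \emph{dirty} once some walker has read a long syllable from it. A step of a round is \emph{ready} if, just before it,
\begin{itemize}
\item the main walker is alone and its residue is not dirty;
\item no follower of this round has succeeded; and
\item no follower was launched in the last $\lceil\sqrt L\rceil$ steps.
\end{itemize}
If the syllable at a ready step is $\xi_*$, the main walker goes from its level $h$ to $h+1$, and we \emph{launch} a follower at level $h-1$. This corresponds to a jump.

\begin{lem}\label{l:visits}
With high probability the following statements hold.
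\begin{enumerate}
\item In any $n$ consecutive steps, a walker of drift $d$ moves by $dn$, up to an error of at most $\sqrt n\log L$.
\item Each round has at most $n_1$ launches.
\item In total, at most $n_2$ syllables are read from any residue.
\item The procedure is not aborted.
\end{enumerate}
\end{lem}

\begin{proof}
All the estimates refer to the procedure up to the moment when it ends or is aborted. Statement (1) follows from Azuma's inequality and a union bound over the walkers and the intervals of steps.

The gap of a follower starts at $2$ and has drift $10v$. By Lemma \ref{l:escape}, a follower fails with conditional probability at most $e^{-v/4}$. So the probability of $n_1$ failures in a round is negligible. This gives (2).

The syllables $(a,1)$ and $(a^{-1},1)$ have probability $q^{-3}$ each, and give the increments $1$ and $-1$ whatever the signs are. So at each visit to a level, a walker steps in the direction of its drift with probability at least $q^{-3}$. By Lemma \ref{l:escape}, with probability at least $v/8$ it then never returns. Hence, outside a negligible event, no walker visits any level more than $n_1$ times.

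By (1), a follower which fails lives for at most
$$
T_0=v^{-2}\log^2L\le L^{1/5}\log^2L
$$
steps. By (1) and \eqref{e:v}, between two launches in one round the main walker rises by at least $L^{2/5}/2$. So the failed followers of a round visit disjoint sets of levels. A round has at most one follower which does not fail. Thus each level is visited by at most six walkers of a given relator. By (1) again, all walkers stay between $-P-o(vN)$ and $vN+o(vN)$, and this range contains at most three levels of each residue. This proves (3).

At each visit to a residue, the syllable has a type in $\cT$ with conditional probability at most $2M\delta=36v$. Put $k=\lceil M/2\rceil$. The probability that this happens $k$ times in the first $n_2$ visits is at most
$$
\binom{n_2}{k}(36v)^k\le\Big(\frac{36e\,vn_2}{k}\Big)^k\le2^{-k},
$$
because $vn_2=O(R\log^2L)=o(M)$. This is negligible, so (4) follows from (3).
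\end{proof}

\begin{lem}\label{l:success}
With high probability the following statements hold for all the relators.
\begin{enumerate}
\item The guide reaches the gap $P$ after $(0.02+o(1))N$ steps.
\item In each round a successful follower is launched within the first $o(N)$ steps, and it lives for $(0.09+o(1))N$ steps.
\item From the residue of a launch, no walker of any relator reads a long syllable at any other step.
\end{enumerate}
\end{lem}

\begin{proof}
Assume the conclusions of Lemma \ref{l:visits}. The gap of the guide starts at $P-H$ and has drift $10v$, which gives (1). In the same way, a follower which does not fail within $T_0$ steps succeeds after $(0.09+o(1))N$ steps.

The expected number of long syllables revealed is at most $RN\theta$. Each of them makes at most two residues dirty, and each residue is visited at most $n_2$ times. By \eqref{e:theta} and Markov's inequality, with high probability there are only $o(N)$ visits to dirty residues altogether. By \eqref{e:v}, outside a negligible event, there is a launch among any $\lceil\sqrt L\rceil$ successive ready steps.

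Consider the steps of the first round which precede the launch of a successful follower (all its steps, if there is no such launch). The guide has already been removed, and $T_0<\sqrt L$. So each of these steps is ready, or comes within $\lceil\sqrt L\rceil$ steps after a launch, or is a visit to a dirty residue. Their number is therefore at most
$$
(2n_1+1)\lceil\sqrt L\rceil+o(N)=o(N).
$$
This proves (2) for the first round. Its successful follower is removed before step $N/2$, so the same argument applies to the second round.

Before a launch its residue is not dirty. After the launch, the probability that one of the next $n_2$ visits to this residue reads a long syllable is at most $n_2\theta$. There are at most $2Rn_1$ launches. So (3) follows from \eqref{e:theta}.
\end{proof}

\subsection{Closing the paths}

\begin{proof}[Proof of Theorem \ref{t:A}]
With high probability the relators admit an outcome of the procedure for which all the above conclusions hold. Fix such an outcome, and give the value $1$ to all the signs which are still unassigned. Every walker now follows the deterministic rule \eqref{e:step}. Two walks which follow this rule along the same syllables, from levels of the same parity, cannot pass each other. They coincide once they have met.

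Fix a relator $r_i$, and read it cyclically from its first break. Continue the main walk through the remaining syllables, of which there are at most $2L^{2/3}=o(vN)$. It ends at a level $h_1=(1+o(1))vN$ of the same parity as $h_0$. Hence
$$
h_0\le h_1-P\le h_0+H.
$$
Let $\zeta$ be the sequence of positions obtained by reading the relator from $\beta_{h_1-P}$ without jumps. Its levels lie between those of the main walker and those of the guide shifted by $P$. These two meet, by Lemma \ref{l:success}(1), and from then on $\zeta$ agrees with the main walk. So $\zeta$ ends at $\beta_{h_1}$, which is the image under $\Theta$ of its starting position.

Define $\pi^0_i$ as follows. It agrees with $\zeta$ until the launch of the successful follower of the first round, and jumps in that syllable. It then goes with this follower, and continues as $\Theta^{-1}\zeta$ once the gap is $P$. Define $\pi^1_i$ in the same way, using the second round. Both are closed paths.

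By Lemma \ref{l:cross}, both paths stay between $\Theta^{-1}\zeta$ and $\zeta$. The first one reaches $\Theta^{-1}\zeta$ before the second one leaves $\zeta$. This gives (P1). We have $\pi^0_i=\pi^1_i$ before the first jump. We have $\pi^1_i=\Theta\pi^0_i$ between the success of the first follower and the second jump. Each of these periods contains at least $N/10$ syllables, which gives (P2).

Up to translation by $P$, the paths follow the walkers of the procedure, except on two parts of $\zeta$: the part before it meets the main walk, and the part after step $N$. Modulo $P$, the levels on these two parts lie between $-o(vN)$ and $(0.2+o(1))vN$. The jumps of all the relators occur at levels $(0.25+o(1))vN$ and $(0.5+o(1))vN$, while $P=(0.9+o(1))vN$. So these two parts avoid the residues of all the jumps. Now (P3) follows from Lemma \ref{l:success}(3).

By Proposition \ref{p:paths} the presentation has a frame, and by Theorem \ref{t:frame} the group is left-orderable.
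\end{proof}

\section{Some consequences}

\begin{cor}
Fix $m\ge2$ and $R\ge1$. With high probability the group $\Ga=\Ga(m,R,L)$ has the following properties.
\begin{enumerate}
\item It acts faithfully on the line and on the circle by orientation preserving homeomorphisms.
\item It has the unique product property. Hence its group algebra over any field has no zero divisors and only trivial units.
\item If $R\ge m$, it is left-orderable but not locally indicable.
\end{enumerate}
\end{cor}

\begin{proof}
Statements (1) and (2) hold for every countable left-orderable group, see \cite{DNR}. For (3), the vector of exponent sums of a relator, divided by $\sqrt L$, tends in law to a nondegenerate Gaussian \cite{Ri}. So with high probability the first $m$ such vectors are linearly independent. Then $\Ga$ does not map onto $\Z$. It is nontrivial by small cancellation.
\end{proof}

\begin{cor}\label{c:density}
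Let $0<d<1/2$ and $CL^2\le R\le q^{dL}$. With high probability $\Ga(m,R,L)$ is infinite, has no nontrivial left-orderable quotient, and does not act faithfully on the circle.
\end{cor}

\begin{proof}
The group maps onto a random group of density $d$, which is infinite with high probability \cite{Gr,Ol}. A left-orderable quotient is torsion-free and acts faithfully on $\R\cup\{\infty\}$. Now apply Theorem \ref{t:B}.
\end{proof}

\begin{remark}
For $R=\lceil CL^2\rceil$ the presentation is still $\lceil\log^2L\rceil$-separated with high probability. So, by Corollary \ref{c:density}, this small cancellation condition alone does not imply left-orderability.
\end{remark}

Theorems \ref{t:A} and \ref{t:B} place the transition between two powers of $L$. We have not determined the exact exponent.

\begin{question}
Is there a number $\tau=\tau(m)\in(0,2]$ such that $\Ga(m,\lfloor L^x\rfloor,L)$ is left-orderable with high probability for $0\le x<\tau$, and is not left-orderable with high probability for $x>\tau$? If so, does $\tau$ depend on $m$?
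\end{question}

\end{document}
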